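\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{qst}{Question}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks on Theorem~\ref{thm:split}}
\newtheorem{exl}{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cauchy}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title{An almost splitting theorem for spatially closed spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C50, 53C23. Secondary: 53C24, 83C75.}
\keywords{Lorentzian geometry, almost splitting, Cauchy hypersurfaces, timelike Ricci curvature}

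\begin{document}

\begin{abstract}
We prove a Lorentzian almost splitting theorem for closed universes. Suppose that a globally hyperbolic spacetime has almost non-negative timelike Ricci curvature and contains a maximal geodesic that is much longer than the time light needs to cross space. Then, outside a set of small relative volume, its Lorentzian distance is close to that of a static product. The exceptional set cannot be avoided, so the literal analog of the theorem of Cheeger and Colding is false. We further show that such a spacetime has virtually nilpotent fundamental group. The main step can be viewed as smoothing a geodesic in the space of Cauchy hypersurfaces, equipped with the Hausdorff-type metric of Lange and Peteranderl.
\end{abstract}

\maketitle

\section{Introduction and main results}

A timelike line is a complete timelike geodesic each segment of which is a longest curve between its endpoints. Where gravity is attractive, such lines exist only in exceptional spacetimes. By the Lorentzian splitting theorem \cite{Es88,Ga89,Ne90}, a globally hyperbolic spacetime with non-negative timelike Ricci curvature that contains one is a static product. For closed universes, Galloway \cite{Ga84} and Bartnik \cite{Ba88} reached the same conclusion from timelike geodesic completeness and an assumption that lets light cross all of space. Bartnik's conjecture that the latter assumption is redundant is not our subject; see \cite{Ga19} and the recent works \cite{GLO26,Mi26,Oh26,Ta26}.

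All these results need geodesics of infinite length. In Riemannian geometry, a long minimizing segment and almost non-negative Ricci curvature already force a space to be close to a product. This almost splitting theorem of Cheeger and Colding \cite{CC96} underlies the structure theory of Ricci limit spaces. With synthetic timelike Ricci bounds \cite{Mc20,CM24} and Lorentzian Gromov--Hausdorff convergence \cite{MiS24,MoS25} now available, the corresponding problem is a basic one: \emph{is the Lorentzian splitting theorem stable?} To our knowledge, no such stability result is known, even for closed universes. The existing proofs, including the elliptic one in \cite{BGMOS24}, rely on local Lipschitz and semiconcavity bounds whose constants depend on the individual metric; see also \cite{GMO26}.

In this work we settle the problem for closed universes that light can cross. The answer is negative if closeness is meant uniformly, and positive if a set of small relative volume may be discarded.

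Throughout, $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $n+1\geq 2$ with Lorentzian distance $d$.

\begin{dfn}
Let $R\geq 10$ and $T\geq 20R$. We call $(M,g,\gamma)$ \emph{$(R,T)$-admissible} if
\begin{enumerate}[label=(H\arabic*)]
\item $\Ric(v,v)\geq -nT^{-2}$ for all unit timelike vectors $v$,
\item $\gamma:[-T,T]\to M$ is a maximal timelike geodesic of unit speed,
\item $M=I^+(\gamma(s-1))\cup I^-(\gamma(s+1))$ for all $|s|\leq 10R$.
\end{enumerate}
\end{dfn}

Condition (H3) says that every radar echo returns to the observer $\gamma$ within two units of time. It fixes the scale and forces the Cauchy hypersurfaces to be compact. The static product $\R\times Z$ over a metric space $(Z,\rho)$ has the Lorentzian distance
\[
 d_Z\big((a,z),(b,z')\big)\coloneqq \sqrt{\big((b-a)_+^2-\rho(z,z')^2\big)_+}\,.
\]
For $z\in Z$, $A\subset Z$, and $s\in(0,1)$, let $Z_s(z,A)$ be the set of points $w$ such that $\rho(z,w)=s\rho(z,z')$ and $\rho(w,z')=(1-s)\rho(z,z')$ for some $z'\in A$.

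\begin{thm}\label{thm:split}
For all $n\geq1$, $R\geq 10$, and $\eps>0$ there is some $T_0$ with the following property. If $(M,g,\gamma)$ is $(R,T)$-admissible with $T\geq T_0$, then there are a compact region $\Omega\supset J(\gamma(1-R),\gamma(R-1))$ bounded by two smooth spacelike Cauchy hypersurfaces, a compact geodesic metric space $(Z,\rho)$ of diameter at most $5$ with a probability measure $\mm$ of full support, a Borel map $\Phi:\Omega\to[-R,R]\times Z$, and a Borel set $G\subset\Omega$ such that
\begin{enumerate}
\item $\vol(G)\geq(1-\eps)\vol(\Omega)$, and $|d(x,y)-d_Z(\Phi(x),\Phi(y))|\leq\eps$ for all $x,y\in G$,
\item $\Phi(G)$ is $\eps$-dense, and $\Phi$ maps the normalized volume of $\Omega$ to a measure within Prokhorov distance $\eps$ of $\frac{1}{2R}\,dt\otimes\mm$,
\item $\mm(Z_s(z,A))\geq s^n\,\mm(A)$ for all $z\in Z$, $s\in(0,1)$, and compact $A\subset Z$.
\end{enumerate}
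\end{thm}

\begin{rems}
(a) Nothing is assumed about sectional curvature, injectivity radius, or volume. In particular, space may collapse. Statement (iii) is a form of the measure contraction property \cite{Oh07,St06}. It expresses that $Z$ has non-negative Ricci curvature and dimension at most $n$, and it implies the Bishop--Gromov inequality.

(b) One cannot take $G=\Omega$; see Example~\ref{exl:well}. The same example shows that the pointwise excess estimate of Abresch and Gromoll \cite{AG90}, which is the starting point of \cite{CC96}, fails for spacetimes.

(c) Condition (H3) plays the role of a diameter bound for the cross-section. We do not prove a version for cross-sections of unbounded size.
\end{rems}

Our approach can be phrased in the framework of Lange and Peteranderl \cite{LP26}. Building on \cite{BE99}, they showed that
\[
 d_J(A,B)\coloneqq\sup_{x\in A,\,y\in B}\big(d(x,y)+d(y,x)\big)
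\]
is an extended metric on the space $\Cauchy_M$ of Cauchy hypersurfaces, and that parallel hypersurfaces form geodesics in it. Takahashi \cite{Ta26} then characterized exact splitting of timelike complete spacetimes by quasi-geodesic \emph{lines} in $(\Cauchy_M,d_J)$. We work with a finite segment instead. The hypersurfaces at constant distance from an endpoint of $\gamma$ form a geodesic in $\Cauchy_M$, but they are too rough for a Bochner-type argument. We replace this geodesic by a smooth curve with almost the same Lipschitz constant. The bound on its $d_J$-speed is a pointwise upper bound on the lapse of the resulting foliation. Together with integral estimates, it stands in for the uniform Lipschitz bounds that are missing in Lorentzian signature.

The same foliation yields a counterpart of the theorem of Fukaya--Yamaguchi \cite{FY92} and Kapovitch--Wilking \cite{KW11} on fundamental groups of almost non-negatively curved manifolds.

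\begin{thm}\label{thm:pi1}
There are $R$ and $T_0$, depending only on $n$, such that every $(R,T)$-admissible spacetime with $T\geq T_0$ has virtually nilpotent fundamental group.
\end{thm}

This gives a singularity theorem with a uniform bound on the lifetime and no assumption on the expansion. We measure the crossing time of $M$ by
\[
 \Theta(M)\coloneqq\sup\{d_J(A,B)\mid A,B\in\Cauchy_M,\ A\cap B\neq\emptyset\}\,.
\]

\begin{cor}\label{cor:life}
If $\Ric(v,v)\geq0$ for all timelike $v$ and $\pi_1(M)$ is not virtually nilpotent, then every timelike curve in $M$ has length at most $C(n)\,\Theta(M)$.
\end{cor}

\textbf{Structure of the paper.} Section~\ref{sec:prelim} collects comparison estimates and first consequences of admissibility. In Section~\ref{sec:smooth} we construct the foliation. We use it in Section~\ref{sec:pyth} to prove an approximate Pythagorean theorem, and in Section~\ref{sec:cross} to construct $Z$ and prove Theorem~\ref{thm:split}. Theorem~\ref{thm:pi1} and Corollary~\ref{cor:life} are proved in Section~\ref{sec:pi1}.

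\section{Lorentzian geometry preliminaries}\label{sec:prelim}

We use the signature $(-,+,\dots,+)$ and refer to \cite{BEE96} for causality theory. For a spacelike hypersurface, $\nu$ is the future unit normal, $K$ the second fundamental form, and $H=\operatorname{tr}K=\operatorname{div}\nu$ the mean curvature. We write $J(x,y)=J^+(x)\cap J^-(y)$.

Until the end of Subsection~\ref{sub:proof}, and again in Section~\ref{sec:pi1}, $(M,g,\gamma)$ is $(R,T)$-admissible and $T$ is large in terms of $n$ and $R$. Constants $C$ and $O(\cdot)$ depend only on $n$ and $R$. We set
\[
 \mu\coloneqq T^{-1/2}\,,\qquad \kappa\coloneqq(3n+1)\mu<\tfrac12\,,\qquad \Lambda\coloneqq(1-n\mu^3)^{-1}\,.
\]

\subsection{Comparison geometry}
We call a pair $x\ll y$ \emph{regular} if $y$ is not a cut point of $x$. This condition is open and invariant under time reversal, and for each $x$ it holds for almost every $y\in I^+(x)$. A regular pair is joined by a unique maximal geodesic $\sigma_{xy}:[0,1]\to M$, and $d$ is smooth near it. Moreover, $d$ is locally Lipschitz on $\{x\ll y\}$; see \cite[Chapter~9]{BEE96} and \cite{Mc20}.

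In polar coordinates $\exp_x(\tau v)$ the volume element is $\mathcal J_v(\tau)\,d\tau\,dv$. By (H1) and the Raychaudhuri equation,
\begin{equation}\label{eq:BG}
 \tau\mapsto \mathcal J_v(\tau)/\sinh^n(\tau/T)\quad\text{is non-increasing up to the cut point;}
\end{equation}
cf.~\cite{TG13}. The map $y\mapsto\sigma_{xy}(s)$ is injective. So for every $x$, every $s\in(0,1]$, and every Borel set $A$ of points $y$ with $(x,y)$ regular and $d(x,y)\leq5R$, we have
\begin{equation}\label{eq:MCP}
 \vol\{\sigma_{xy}(s)\mid y\in A\}\geq(1-\mu)\,s^{n+1}\vol(A)\,.
\end{equation}

Let $p=\gamma(-T)$ and $q=\gamma(T)$. On $I^+(p)\cap I^-(q)$ we define
\[
 b^-\coloneqq d(p,\cdot)-T\ \leq\ b^+\coloneqq T-d(\cdot,q)\,.
\]
Let $Y$ and $X$ be the future unit tangents of the maximal geodesics from $p$ and to $q$, respectively. They are defined almost everywhere, and $db^-=-g(Y,\cdot)$, $db^+=-g(X,\cdot)$. On the compact, causally convex set $\mathcal K\coloneqq J(\gamma(-9R),\gamma(9R))$, both $d(p,\cdot)$ and $d(\cdot,q)$ exceed $T/2$. The following standard estimates are proved in Appendix~\ref{app}.

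\begin{lem}\label{lem:comp}
Let $S,S'\subset\mathcal K$ be smooth spacelike hypersurfaces without boundary.
\begin{enumerate}
\item At a maximum of $b^-|_S$ we have $H\leq3n\mu^2$, and at a minimum of $b^+|_S$ we have $H\geq-3n\mu^2$.
\item If $d|_{S'\times S}$ attains a maximum $\ell>0$ at $(x',x)$, then $H_S(x)-H_{S'}(x')\leq n\mu^4\ell$.
\item For Lipschitz functions $\chi\geq0$ supported in $\mathcal K$, both $\int X(\chi)\,d\vol$ and $-\int Y(\chi)\,d\vol$ are at most $3n\mu^2\int\chi\,d\vol$.
\end{enumerate}
\end{lem}

\subsection{Admissible spacetimes}

\begin{lem}\label{lem:radar}
\begin{enumerate}
\item For every $x\in\mathcal K$ there is some $s$ with $\gamma(s)\leq x\leq\gamma(s+2)$. In particular, $s\leq b^-(x)\leq b^+(x)\leq s+2$.
\item There are compact, smooth, spacelike Cauchy hypersurfaces $S_\pm\subset\mathcal K$ such that $S_-\subset I^-(S_+)$, $b^+\leq2-8R$ on $S_-$, and $b^+\geq8R$ on $S_+$.
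\item There is a smooth function $t$ near $\mathcal K$ such that, on $\mathcal K$, we have $|t-b^+|\leq\mu$ and $dt(v)\geq1$ for all future unit timelike vectors $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $s$ be maximal with $\gamma(s)\leq x$. By (H3) we have $x\ll\gamma(s'+2)$ for $s'$ slightly larger than $s$. Hence $x\leq\gamma(s+2)$. The bounds follow from the reverse triangle inequality.

(ii) Let $|s|\leq9R$. By (H3) the achronal boundary $\partial J^+(\gamma(s))$ lies in $J(\gamma(s),\gamma(s+2))$ and is thus compact. An inextendible timelike curve leaves $J^+(\gamma(s))$ to the past. It also leaves $J^-(\gamma(s+2))$ to the future, and so enters $I^+(\gamma(s))$. Therefore $\partial J^+(\gamma(s))$ is a Cauchy hypersurface.

The open set $V_s=I^+(\gamma(s))\setminus J^+(\gamma(s+1))$ is causally convex, contains $\partial J^+(\gamma(s+\frac12))$, and lies in $J(\gamma(s),\gamma(s+3))$. By \cite{BS03} it has a smooth spacelike Cauchy hypersurface, which is then one of $M$. We take $S_-\subset V_{-8R-1}$ and $S_+\subset V_{8R}$.

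(iii) Almost everywhere near $\mathcal K$, the covector $db^+$ is bounded and lies in the convex set of covectors that are at least $1$ on all future unit timelike vectors. Mollify $b^+$ in finitely many charts and use a partition of unity. For any $\eta>0$ this gives a smooth function that is $\eta$-close to $b^+$ and whose differential is at least $1-\eta$ on these vectors. Divide it by $1-\eta$ for small $\eta$.
\end{proof}

\section{Smoothing a geodesic in the space of Cauchy hypersurfaces}\label{sec:smooth}

By the reverse triangle inequality, the level sets of $b^+$ at heights $c,c'\in[-6R,6R]$ have $d_J$-distance $|c-c'|$; cf.~\cite[Subsection~5.5]{LP26}. We smooth them by solving $H=\mu(t-c)$. Regularizing terms of this kind go back to \cite{Ba84,Ga84}.

\subsection{A Lipschitz curve of smooth Cauchy hypersurfaces}
We use the following theorem of Gerhardt \cite{Ge83,Ge00} and Bartnik \cite[Theorem~4.1]{Ba84}. Let $S_-\subset I^-(S_+)$ be compact, smooth, spacelike Cauchy hypersurfaces, and let $F$ be smooth on the closed region between them. If $H>F$ on $S_-$ and $H<F$ on $S_+$, then this region contains a smooth spacelike Cauchy hypersurface with $H=F$.

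\begin{prp}\label{prp:curve}
For each $|c|\leq6R$ there is exactly one smooth spacelike Cauchy hypersurface $\Sigma_c$ between $S_-$ and $S_+$ with $H=\mu(t-c)$. On $\Sigma_c$ we have
\begin{equation}\label{eq:sandwich}
 c-2-\kappa\leq b^-\leq c+\kappa\quad\text{and}\quad c-\kappa\leq b^+\leq c+2+\kappa\,.
\end{equation}
Moreover, $d_J(\Sigma_c,\Sigma_{c'})\leq\Lambda|c-c'|$.
\end{prp}

\begin{proof}
Choose a smooth non-decreasing function $\psi$ that vanishes on $[-7R,7R]$ and for which $F=\mu(t-c)+\psi(t)$ satisfies the two barrier inequalities. Then $H=F$ has a solution.

Consider any solution of $H=F$ or of $H=\mu(t-c)$ between $S_-$ and $S_+$. By Lemma~\ref{lem:comp}, (i), we have $t\geq c-3n\mu$ at a minimum of $b^+$, so $b^+\geq c-\kappa$ on the whole solution. At a maximum of $b^-$ we have $t\leq c+3n\mu$, and hence $b^-\leq b^+\leq c+\kappa$ there. Since $b^+-b^-\leq2$, this proves \eqref{eq:sandwich}. In particular, $|t|\leq7R$ on the solution, so $\psi(t)=0$.

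Let $\Sigma$ and $\Sigma'$ be solutions for $c$ and $c'$. Suppose that $d|_{\Sigma'\times\Sigma}$ has a maximum $\ell>0$ at $(x',x)$. Then $t(x)-t(x')\geq\ell$, and Lemma~\ref{lem:comp}, (ii), gives
\[
 \mu(\ell+c'-c)\leq H_\Sigma(x)-H_{\Sigma'}(x')\leq n\mu^4\ell\,.
\]
Thus $\ell\leq\Lambda(c-c')$. Exchanging $\Sigma$ and $\Sigma'$, we find $d_J(\Sigma,\Sigma')\leq\Lambda|c-c'|$. Since $d_J$ is a metric \cite[Theorem~1.1]{LP26}, uniqueness follows as well.
\end{proof}

\subsection{Integral estimates}
Let $W_a$ be the closed region between $\Sigma_{-a}$ and $\Sigma_a$. We write $\Sigma=\Sigma_0$, denote its area by $|\Sigma|$, and let $m$ be its normalized area measure. We put $\omega\coloneqq\vol/|\Sigma|$.

\begin{prp}\label{prp:fol}
The $\Sigma_c$ foliate $W_{6R}$. This region can be identified with $[-6R,6R]\times\Sigma$ such that $\Sigma_c=\{u=c\}$ and $g=-N^2du^2+h_u$. With $\lambda\coloneqq du\otimes m$, the following statements hold.
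\begin{enumerate}
\item $0<N\leq\Lambda$ and $d\omega=(1+O(\mu))N\,d\lambda$.
\item $\gamma(u(x)-2-\kappa)\leq x\leq\gamma(u(x)+2+\kappa)$, and $|u(\gamma(s))-s|\leq\kappa$. In particular, $x\ll y$ whenever $u(y)-u(x)\geq5$.
\item $\displaystyle\int_{W_{2R}}\big(|N-1|+|\nabla N|^2+N|K|^2\big)\,d\lambda\leq C\mu$.
\end{enumerate}
Here $\nabla N$ is the gradient along the leaves.
\end{prp}

\begin{proof}
The linearization of $H-\mu t$ at $\Sigma_c$ under normal variations is $\Delta-V$, where
\[
 V=|K|^2+\Ric(\nu,\nu)+\mu\,\nu(t)\geq|K|^2+\mu/\Lambda\,.
\]
This operator is invertible. By the implicit function theorem and uniqueness, $\Sigma_c$ depends smoothly on $c$. Its normal speed $N$ solves
\begin{equation}\label{eq:lapse}
 -\Delta N+VN=\mu\,.
\end{equation}
The minimum principle gives $N>0$. As the leaves are Cauchy hypersurfaces, the flow of $N\nu$ provides the claimed identification.

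The curve $u\mapsto(u,z)$ has length $\int N\,du$, so the bound on $d_J$ gives $N\leq\Lambda$. By \eqref{eq:sandwich} we have $|H|\leq3\mu$. The area element of the leaves has logarithmic derivative $NH$, and (i) follows. Statement (ii) follows from \eqref{eq:sandwich} and Lemma~\ref{lem:radar}, (i). Integrating \eqref{eq:lapse} against $1$ and against $N$ over each leaf bounds the last two terms in (iii).

It remains to estimate $N-1$. Put $P_X=-g(\nu,X)\geq1$ and $P_Y=-g(\nu,Y)\geq1$. Then
\[
 \nu(u)=\frac1N\,,\quad X(u)=\frac{P_X}N\,,\quad \nu(b^+)=P_X\,,\quad X(b^+)=1\,,
\]
and the same identities hold for $Y$ and $b^-$. Let $\vartheta$ be smooth with $0\leq\vartheta'\leq1$, equal to the identity on $[-4R,4R]$, and locally constant outside $[-4R-1,4R+1]$. By \eqref{eq:sandwich} the functions
\[
 \chi^-=\vartheta(b^-+4)-\vartheta(u)\quad\text{and}\quad\chi^+=\vartheta(u+4)-\vartheta(b^+)
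\]
take values in $[0,5]$, are supported in $W_{5R}$, and are at least $1$ on $W_{3R}$. Moreover,
\begin{align*}
 (\nu-Y)(\chi^-)&=(P_Y-1)\big(\vartheta'(b^-+4)+\vartheta'(u)/N\big)\geq0\,,\\
 (X-\nu)(\chi^+)&=(P_X-1)\big(\vartheta'(b^+)+\vartheta'(u+4)/N\big)\geq0\,.
\end{align*}
The first line, the divergence theorem, and Lemma~\ref{lem:comp}, (iii), give
\[
 \mu\int\chi^-(t-u)\,d\omega=\int\chi^-H\,d\omega=-\int\nu(\chi^-)\,d\omega\leq-\int Y(\chi^-)\,d\omega\leq C\mu^2\,.
\]
Set $w=b^+-u$. Since $w\geq-\kappa$ and $|t-b^+|\leq\mu$, we conclude that $\int_{W_{3R}}N|w|\,d\lambda\leq C\mu$. The second line gives
\[
 \int_{W_{3R}}\frac{P_X-1}{N}\,d\omega\leq\int X(\chi^+)\,d\omega+\int\chi^+H\,d\omega\leq C\mu\,.
\]
Hence $E(z)\coloneqq\mu+\int_{-3R}^{3R}(N|w|+P_X-1)(u,z)\,du$ satisfies $\int E\,dm\leq C\mu$.

It now suffices to show $\int_{-2R}^{2R}|N-1|\,du\leq CE(z)$ for almost every $z$, and we may assume that $E(z)$ is small. From $\partial_uw=NP_X-1$ and $w\geq-\kappa$ we obtain
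\begin{equation}\label{eq:line}
 \int_{u_1}^{u_2}(1-N)\,du\leq w(u_1,z)+CE(z)\qquad\text{for }-3R\leq u_1\leq u_2\leq3R\,.
\end{equation}
As $w\leq3$, this implies $\int_{-3R}^{-2R}N\,du\geq1$. So there is some $u_1\in[-3R,-2R]$ with $|w(u_1,z)|\leq E(z)$. We apply \eqref{eq:line} to this $u_1$ and $u_2=2R$, and use $|1-N|\leq1-N+2(\Lambda-1)$.
\end{proof}

\section{An approximate Pythagorean theorem}\label{sec:pyth}

From now on we work in the causally convex region $W\coloneqq W_{2R}$. Besides \eqref{eq:BG} we only use Proposition~\ref{prp:fol}, whose conclusions are invariant under time reversal. So all time-dual statements hold as well.

On $W$ the measures $\omega$ and $\lambda$ have the same null sets and differ by at most $C\mu$ in total variation. With $\delta\coloneqq\sqrt\mu$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:f}
 \int_Wf\,d\omega\leq C\delta\,,\qquad\text{where }f\coloneqq|K|+\frac{|\nabla N|}{N}+\Big|\frac1N-1\Big|\,.
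\end{equation}

\subsection{Timelike geodesics}
Let $\sigma$ be a future-directed timelike geodesic in $W$. Write $\dot\sigma=P\nu+\xi$ with $\xi\perp\nu$, so that $|\xi|<P$. We have $P'=-K(\xi,\xi)-P\,\xi(\log N)$, and therefore
\begin{equation}\label{eq:ode}
 \big|(1/P)'\big|\leq f\circ\sigma\,,\qquad(u\circ\sigma)'=P/N\,.
\end{equation}
For $\sigma=\sigma_{xy}$ we write $P_{xy}$ for $P$, and we put $D=D(x,y)\coloneqq u(y)-u(x)$. Then
\begin{equation}\label{eq:steep}
 d(x,y)\leq\int_0^1P_{xy}\,ds\leq\Lambda D\leq5R\,.
\end{equation}
In this subsection, double integrals extend over the regular pairs in $W$.

We first record the analog of the segment inequality of \cite{CC96}; see \cite{GKOS22} for a different Lorentzian version. For Borel functions $F\geq0$ on $W$,
\begin{equation}\label{eq:segment}
 \iint\int_0^1F(\sigma_{xy}(s))\,ds\,d\omega(x)\,d\omega(y)\leq C\int_WF\,d\omega\,.
\end{equation}
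Indeed, for $s\geq\frac12$ we fix $x$ and apply \eqref{eq:MCP}, and for $s\leq\frac12$ we fix $y$ and apply its time-dual. By \eqref{eq:f} the function $\mathcal E(x,y)\coloneqq\min\{1,\int_0^1f\circ\sigma_{xy}\,ds\}$ thus satisfies
\begin{equation}\label{eq:E}
 \iint\mathcal E\,d\lambda\,d\lambda\leq C\delta\,.
\end{equation}

\begin{lem}\label{lem:affine}
If $\mathcal E(x,y)\leq1/(10R)$, then for all $s\in[0,1]$
\[
 |P_{xy}(s)-D|+|u(\sigma_{xy}(s))-u(x)-sD|\leq C\mathcal E(x,y)\,.
\]
\end{lem}

\begin{proof}
By \eqref{eq:steep} we have $P\leq5R$ somewhere. By \eqref{eq:ode} it follows that $P\leq10R$ everywhere and that the oscillation of $P$ is at most $C\mathcal E$. Moreover, $u(\sigma_{xy}(s))-u(x)$ differs from $\int_0^sP$ by at most $10R\,\mathcal E$. Taking $s=1$ compares $P$ with $D$.
\end{proof}

On the remaining pairs $P$ may be huge, which corresponds to a sudden jump of $d$. In Riemannian geometry such jumps are excluded because distance functions are $1$-Lipschitz. The next lemma replaces this fact.

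\begin{lem}\label{lem:jump}
We have
\[
 \iint|P_{xy}(1)-D|\,d\lambda(x)\,d\omega(y)+\iint|N(y)P_{xy}(1)-D|\,d\lambda(x)\,d\lambda(y)\leq C\delta\,.
\]
\end{lem}

\begin{proof}
Fix $x$. Consider a unit speed geodesic $\tau\mapsto\exp_x(\tau v)$ up to its cut point or its exit from $W$, and let $\hat P(\tau)$ be the $\nu$-component of its velocity. At $y=\exp_x(\tau v)$ we have $P_{xy}(1)=\tau\hat P(\tau)$. Moreover, $\int\hat P\,d\tau\leq5R$.

Suppose that $\tau\hat P(\tau)>20R$. Somewhere in $[\tau/2,\tau]$ we have $\hat P\leq10R/\tau$, so \eqref{eq:ode} gives $\int_{\tau/2}^\tau f\geq\tau/(20R)$. By \eqref{eq:BG} it follows that
\[
 \tau\mathcal J_v(\tau)\leq C\int_{\tau/2}^\tau f\,\mathcal J_v\leq C\int f\,\mathcal J_v\,,
\]
where the last integral extends over the whole geodesic. We multiply by $\hat P(\tau)$, integrate over all such $\tau$, and then integrate over $v$. This yields
\[
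 \int_{\{P_{xy}(1)>20R\}}P_{xy}(1)\,d\omega(y)\leq C\int_Wf\,d\omega\leq C\delta\qquad\text{for every }x\,.
\]
Where $P_{xy}(1)\leq20R$, Lemma~\ref{lem:affine} gives $|P_{xy}(1)-D|\leq C\mathcal E$. With \eqref{eq:E} this bounds the first integral. For the second one, use $|NP-D|\leq N|P-D|+4R\,|N-1|$.
\end{proof}

\subsection{The distance between worldlines}
We now consider a sequence of $(R,T_j)$-admissible spacetimes with $T_j\to\infty$, and we usually drop the index $j$. The points $z,z',z_0\in\Sigma$ are chosen independently at random with law $m$. We write $A\lesssim B$ if $(A-B)_+\to0$ in probability as $j\to\infty$, and $A\approx B$ if $A\lesssim B\lesssim A$.

Put $Q(x,y)\coloneqq D(x,y)^2-d(x,y)^2$. Our candidate for the spatial distance is
\[
 r(z,z')\coloneqq\sqrt{Q\big((-R,z),(R,z')\big)_+}\,.
\]
For $|a|\leq R+2$, the arrival time $\alpha(a)\coloneqq\inf\{b\mid(a,z)\ll(b,z')\}$ lies in $[a,a+5]$. We measure the failure of the Pythagorean theorem by
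\[
 e(z,z')\coloneqq\sup_{|a|,|b|\leq R+1}\Big(\big|d((a,z),(b,z'))^2-\big((b-a)_+^2-r(z,z')^2\big)_+\big|+\big|\alpha(a)-a-r(z,z')\big|\Big)\,.
\]

\begin{prp}\label{prp:pyth}
We have $e(z,z')\approx0$. In particular, $r(z,z')\lesssim5$.
\end{prp}

\begin{proof}
Regard $Q$ as a function of $(a,b)$, where $x=(a,z)$ and $y=(b,z')$. It is continuous, and it is locally Lipschitz where $x\ll y$. At regular pairs,
\[
 \partial_bQ=2\big(D-N(y)P_{xy}(1)\big)\,,\qquad\partial_aQ=2\big(N(x)P_{xy}(0)-D\big)\,.
\]
By Lemma~\ref{lem:jump} and its time-dual, $\iint_{\{x\ll y\}}(|\partial_aQ|+|\partial_bQ|)\,da\,db\approx0$. Fix $(z,z')$ for which this integral is at most $\eta^2$, where $\eta<1/10$.

There is some $b_1\in[2R-1,2R]$ for which $Q(\cdot,b_1)$ has variation at most $\eta^2$ on $[-R-2,R+2]$. For all $a$ in this interval outside a set of measure at most $\eta$, the function $Q(a,\cdot)$ has variation at most $\eta$ on $[\alpha(a),2R]$. For these $a$, it is therefore $2\eta$-close on $[\alpha(a),2R]$ to a constant that does not depend on $a$. At $b=\alpha(a)$ we have $Q=(\alpha(a)-a)^2\in[0,25]$. So there is some $\bar r\in[0,6]$ with
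\[
 |Q(a,b)-\bar r^2|\leq4\eta\ \text{ for }b\geq\alpha(a)\,,\qquad|\alpha(a)-a-\bar r|\leq2\sqrt\eta\,.
\]
Since $d=0$ for $b\leq\alpha(a)$, we obtain $|d^2-((b-a)_+^2-\bar r^2)_+|\leq4\eta$ for all $b$.

Both $d$ and $\alpha$ are monotone in $a$. Hence the last two estimates extend to all $|a|\leq R+1$, with error $C\sqrt\eta$. Evaluating at $(a,b)=(-R,R)$ shows that $|r^2-\bar r^2|\leq C\sqrt\eta$, and the claim follows.
\end{proof}

\section{The cross-section}\label{sec:cross}

\subsection{Metric space properties}
The function $r$ is defined in terms of future-directed curves, so it is not obvious that it is almost symmetric. We deduce this from the next two lemmas.

\begin{lem}\label{lem:lip}
We have $|r(z_0,z')-r(z_0,z)|\lesssim r(z,z')$ and $|r(z',z_0)-r(z,z_0)|\lesssim r(z,z')$.
\end{lem}

\begin{proof}
Choose $a_0\in[-R,1-R]$, $a\in[-4,-3]$, and $b\in[3,4]$ uniformly at random. Put $o=(a_0,z_0)$, $x=(a,z)$, and $y=(b,z')$. Then $W_4\subset I^+(o)$ and $x\ll y$. By Proposition~\ref{prp:pyth}, the values $Q(o,x)$, $Q(o,y)$, and $Q(x,y)$ are asymptotic to $r(z_0,z)^2$, $r(z_0,z')^2$, and $r(z,z')^2$, respectively.

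Fix $\eta>0$. By \eqref{eq:steep} we have $Q\geq-\eta^2$ on timelike related pairs for large $j$. So $\phi\coloneqq\sqrt{Q(o,\cdot)+2\eta^2}\geq\eta$ is Lipschitz on $W_4$. At a point $w$ for which $(o,w)$ is regular, put $P=P_{ow}(1)$, $D=D(o,w)$, and $A=|P-D|$. The derivatives of $Q(o,\cdot)$ at $w$ satisfy
\[
 |\nabla Q|=2\sqrt{Q+P^2-D^2}\leq2\phi+C(A+\sqrt A)\,,\qquad|\nu(Q)|=2\,|D/N-P|\leq C(A+f)\,.
\]
With $F_o\coloneqq A+\sqrt A+f$ this gives $|\nabla\phi|\leq1+CF_o/\eta$ and $|\nu(\phi)|\leq CF_o/\eta$.

By Lemma~\ref{lem:jump} and \eqref{eq:f}, the expectation of $\int_{W_4}F_o\,d\omega$ tends to $0$. By \eqref{eq:segment}, it follows that $\int_0^1F_o\circ\sigma_{xy}\,ds\approx0$, and that almost surely $\sigma_{xy}$ spends no time in the cut locus of $o$. By \eqref{eq:E} and Lemma~\ref{lem:affine}, we have $P_{xy}\approx D(x,y)\leq8$ uniformly along $\sigma_{xy}$. Thus $|\xi|^2=P_{xy}^2-d(x,y)^2\approx r(z,z')^2$ uniformly, and
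\[
 |\phi(y)-\phi(x)|\leq\int_0^1\big(|\xi|+C\eta^{-1}P_{xy}\,F_o\circ\sigma_{xy}\big)\,ds\lesssim r(z,z')\,.
\]
As $\eta$ is arbitrary, the first inequality follows. The second one is its time-dual.
\end{proof}

\begin{lem}\label{lem:balls}
For every $\eta\in(0,1)$ there is some $c(\eta)>0$ such that $m\{z_0\mid r(z_0,z')\leq\eta\}\geq c(\eta)$ with probability tending to $1$.
\end{lem}

\begin{proof}
Let $s=\eta/10$, and let $y=(b,z')$ with $b\in[3,4]$ chosen at random. By \eqref{eq:E} and Lemma~\ref{lem:affine}, with probability tending to $1$ the points $x\in[-4,-3]\times\Sigma$ with $u(\sigma_{xy}(1-s))\geq b-9s$ have $\omega$-measure at least $1/2$. By the time-dual of \eqref{eq:MCP}, the set $I^-(y)\cap\{u\geq b-9s\}$ then has $\omega$-measure at least $s^{n+1}/4$. This set lies in $[b-9s,b]\times U$, where $U=\{z_0\mid(b-9s,z_0)\ll y\}$. Hence $m(U)\geq s^n/72$. Every $z_0\in U$ satisfies $r(z_0,z')\leq9s+e(z_0,z')$, so Proposition~\ref{prp:pyth} concludes the proof.
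\end{proof}

\begin{cor}\label{cor:metric}
We have $r(z,z')\approx r(z',z)$ and $r(z_0,z')\lesssim r(z_0,z)+r(z,z')$.
\end{cor}

\begin{proof}
The triangle inequality is contained in Lemma~\ref{lem:lip}. Fix $\eta>0$. By Lemmas~\ref{lem:lip} and~\ref{lem:balls}, for $(z,z')$ in a set of measure tending to $1$ there is a point $z_0$ with $r(z_0,z')\leq\eta$ and
\[
 |r(z_0,z')-r(z_0,z)|\leq r(z,z')+\eta\,,\qquad|r(z',z)-r(z_0,z)|\leq r(z_0,z')+\eta\,.
\]
Then $r(z',z)\leq r(z_0,z)+2\eta\leq r(z,z')+4\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}\label{sub:proof}
Arguing by contradiction, it suffices to show that any sequence with $T_j\to\infty$ has a subsequence along which the conclusion holds. We take $\Omega=W_R$. It contains the required diamond by Proposition~\ref{prp:fol}, (ii).

\emph{A finite approximation.} Fix a small $\eta>0$ and some $k$ with $(1-c(\eta))^k\leq\eta^2$. Choose $z_1,\dots,z_k\in\Sigma$ independently at random. By Lemma~\ref{lem:balls}, the expected measure of $\{z\mid\min_ir(z_i,z)>\eta\}$ is at most $\eta^2+o(1)$. We combine this with Propositions~\ref{prp:fol} and~\ref{prp:pyth}, Lemma~\ref{lem:balls}, Corollary~\ref{cor:metric}, and Markov's inequality. For large $j$ we find distinct points $z_1,\dots,z_k$ and a Borel set $\Sigma'\subset\Sigma\setminus\{z_1,\dots,z_k\}$ with $m(\Sigma')\geq1-2\eta$ such that the following holds.
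\begin{enumerate}[label=(\alph*)]
\item For each $z\in\Sigma'$, on pairs and triples of distinct points in $\{z,z_1,\dots,z_k\}$ we have $e\leq\eta$, and $r$ is symmetric and satisfies the triangle inequality up to an error $\eta$.
\item For each $z\in\Sigma'$ there is some $\pi(z)\in\{z_1,\dots,z_k\}$ with $r(\pi(z),z)\leq\eta$.
\item $m\{z\mid r(z,z_i)\leq2^{-l}\}\geq c(2^{-l})$ for all $i$ and all $l\geq1$ with $2^{-l}\geq\eta$.
\item $\int_{-2R}^{2R}|N(u,z_i)-1|\,du\leq\eta$ for all $i$.
\end{enumerate}
By a diagonal argument we may let $\eta=\eta_j\to0$. We choose $\pi$ to be Borel and extend it to $\Sigma$ by a constant. By (a), the formula
\[
 \rho_j(z_i,z_{i'})=\max\{r(z_i,z_{i'}),r(z_{i'},z_i)\}+2\eta\qquad(i\neq i')
\]
defines a metric on $Z_j=\{z_1,\dots,z_k\}$, of diameter at most $5+o(1)$.

For $z\in\Sigma'$ and $|a|\leq R$, statements (a) and (b) give
\[
 (a-4\eta,\pi(z))\ll(a,z)\ll(a+4\eta,\pi(z))\,.
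\]
Hence, for $z,z'\in\Sigma'$, the distance $d((a,z),(b,z'))$ lies between
\[
 d\big((a+4\eta,\pi(z)),(b-4\eta,\pi(z'))\big)\quad\text{and}\quad d\big((a-4\eta,\pi(z)),(b+4\eta,\pi(z'))\big)\,.
\]
Both numbers equal $d_{Z_j}((a,\pi(z)),(b,\pi(z')))+o(1)$, uniformly. This follows from (a) if $\pi(z)\neq\pi(z')$, and from (d) and \eqref{eq:steep} otherwise.

\emph{The limit.} By (a)--(c), for every fixed radius all balls in $Z_j$ eventually have $\pi_*m$-measure bounded below by a positive constant. So the compactness theorems of Gromov and Prokhorov apply. Along a subsequence, there are $o(1)$-isometries from $Z_j$ to a compact metric space $(Z,\rho)$ under which $\pi_*m$ converges weakly to a measure $\mm$ of full support. We compose $\pi$ with these maps and put $\Phi(a,z)=(a,\pi(z))$ and $G=[-R,R]\times\Sigma'$. Since $\omega-\lambda\to0$ in total variation, statements (i) and (ii) hold for large $j$.

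\emph{Measure contraction.} Let $z\in Z$, let $A\subset Z$ be compact, and let $A'$ be a compact neighborhood of $A$. Choose $x_j\in G$ with $\Phi(x_j)\to\bar x\coloneqq(-4,z)$. The points $y\in G$ with $\Phi(y)\in[3,4]\times A'$ lie in $I^+(x_j)$ and have $\omega$-measure at least $\mm(A)-o(1)$. By \eqref{eq:MCP}, those of the points $\sigma_{x_jy}(s)$ that lie in $G$ form a set $A_j$ with $\omega(A_j)\geq s^{n+1}\mm(A)-o(1)$.

Let $\bar w=(c,w)$ be a limit point of the sets $\Phi(A_j)$. Then there is some $\bar y=(b,z')\in[3,4]\times A'$ with
\[
 d_Z(\bar x,\bar w)=s\,d_Z(\bar x,\bar y)>0\quad\text{and}\quad d_Z(\bar w,\bar y)=(1-s)\,d_Z(\bar x,\bar y)\,.
\]
Apply the equality case of the reverse triangle inequality in the Minkowski plane to the vectors $(c+4,\rho(z,w))$ and $(b-c,\rho(w,z'))$. It shows that $c+4=s(b+4)$ and $w\in Z_s(z,A')$. So all limit points lie in the compact set $[7s-4,8s-4]\times Z_s(z,A')$. By weak convergence,
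\[
 s\,\mm(Z_s(z,A'))\geq s^{n+1}\mm(A)\,.
\]
Shrinking $A'$ to $A$ proves (iii). Finally, we apply (iii) to small balls $A$ and use that $\mm$ has full support. By compactness, any two points of $Z$ have a midpoint, so $Z$ is geodesic. \qed

\subsection{Necessity of the exceptional set}
The following spacetime contains a tiny but deep gravitational well. It is modeled on the Majumdar--Papapetrou solutions \cite{Ma47}. Here $c$ and $C$ are positive absolute constants.

\begin{exl}\label{exl:well}
Let $(S^3,h)$ be the unit sphere, and let $\theta$ be the distance from a point $x_0$. For small $\beta>0$, let $0\leq\varrho\leq C\beta^{-6}$ be a smooth function of integral $1$ supported in $B=\{\theta\leq\beta^2\}$. Define $U$ by
\[
 \Delta_hU=\beta\big(|S^3|^{-1}-\varrho\big)\quad\text{and}\quad\min U=1\,.
\]
The Green function of $S^3$ equals $1/(4\pi\operatorname{dist})$ up to a bounded term. Hence $U\leq C(1+\beta/(\theta+\beta^2))$ everywhere, and $U\geq c/\beta$ on $B$. On $\R\times S^3$ consider
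\[
 g=-U^{-2}dt^2+U^2h\,.
\]
Put $\varphi=-\log U$, so that $\Delta_h\varphi\geq|d\varphi|_h^2-\beta$. Let $\nu=U\partial_t$, and let $v$ be an $h$-unit vector. The mixed Ricci components vanish, and
\[
 U^2\Ric(\nu,\nu)=\Delta_h\varphi\,,\qquad\Ric(v,v)=2-2\,d\varphi(v)^2+\Delta_h\varphi\,.
\]
Thus $\Ric(\nu,\nu)\geq-\beta$ and $\Ric(\nu,\nu)+\Ric(v/U,v/U)\geq0$. It follows that $\Ric\geq-\beta$ on all unit timelike vectors.

Let $U(x_1)=1$. Then $\gamma(t)=(t,x_1)$ is a timelike line. Causality is governed by the metric $U^4h$, whose diameter is bounded independently of $\beta$. A causal curve between $\gamma$ and $x=(0,x_0)$ spends coordinate time at least $c^2$ in $B$, where the lapse is at most $\beta/c$. We rescale $g$ by a fixed constant. For any $R$ and $T$, and all sufficiently small $\beta$, we obtain an $(R,T)$-admissible spacetime with a point $x\in J(\gamma(-1),\gamma(1))$ such that
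\[
 d(\gamma(-s),x)+d(x,\gamma(s))\leq2s-c_0\qquad\text{for all }s\geq1\,,
\]
where $c_0>0$ is an absolute constant.

In a product over a space of diameter at most $5$, points whose times differ by $D\geq5$ have distance between $D-25/D$ and $D$. If Theorem~\ref{thm:split}, (i), held with $G=\Omega$, then taking $s=R-1$ would give $c_0\leq3\eps+50/(R-3)$. This is false for large $R$ and small $\eps$.
\end{exl}

\begin{qst}
Does a version of Theorem~\ref{thm:split} for causal diamonds hold without (H3)? Is the space $Z$ constructed above an $\mathsf{RCD}(0,n)$ space?
\end{qst}

\section{The fundamental group}\label{sec:pi1}

The universal cover $\tilde M$ is globally hyperbolic and satisfies (H1). We lift $u$, $\omega$, and $\gamma$ to it, and we denote its deck group by $\Gamma$. Let $R=2L$, where $L\geq10^4$ is fixed at the end. We take $T$ so large that slabs $\{a\leq u\leq a+h\}\subset W$ with $h\geq1$ have $\omega$-measure between $h/2$ and $2h$, and that $d\leq D+1$ on causally related pairs over $W$. The constants $K_i$ below depend only on $n$.

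\subsection{A doubling estimate}
For $a\leq b$ we consider the finite sets
\[
 B(a,b)\coloneqq\{\phi\in\Gamma\mid\tilde\gamma(a)\leq\phi\tilde\gamma(b)\}\,,\qquad\beta(a,b)\coloneqq|B(a,b)|\,.
\]
They contain $1$, grow with the interval, and satisfy $B(a,b)B(b,c)\subset B(a,c)$. Let $\sharp(x,y)$ be the number of homotopy classes of causal curves from $x$ to $y$ in $M$. Concatenation of curves shows that
\begin{align*}
 \sharp(x,y)&\geq\beta(a,b)\quad\text{if }x\leq\gamma(a)\text{ and }\gamma(b)\leq y\,,\\
 \sharp(x,y)&\leq\beta(a,b)\quad\text{if }\gamma(a)\leq x\text{ and }y\leq\gamma(b)\,.
\end{align*}
For a lift $\tilde x$ of $x$, the part of $J^+(\tilde x)$ over a set $U$ has measure $\int_U\sharp(x,\cdot)\,d\omega$. We use these facts together with $\gamma(u(x)-3)\ll x\ll\gamma(u(x)+3)$. All times in the next lemma are assumed to lie in $[-3L,3L]$.

\begin{lem}\label{lem:count}
\begin{enumerate}
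\item Let $c-a=100h\geq300$ and $b=(a+c)/2$. Then
\[
 \beta(a,c)\leq K_1\max\{\beta(a-3h,b+h),\beta(b-h,c+3h)\}\,.
\]
\item Let $10\leq l\leq L/3$ and $0\leq a-a_0\leq50l$. Then $\beta(a,a+l)\leq K_2\,\beta(a_0,a_0+3l)$. The time-dual statement holds as well.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the regular pairs $(\tilde x,\tilde y)$ in $\tilde M$, modulo $\Gamma$, with $u(\tilde x)\in[a-2h,a-h]$ and $u(\tilde y)\in[c+h,c+2h]$. Their measure is at least $\beta(a,c)h^2/4$. We fix $\tilde x$ and apply \eqref{eq:MCP} with $s=\frac12$. This shows that the pairs whose midpoint lies in $\{u\leq b\}$ have measure at most
\[
 2^{n+2}\cdot2h\cdot200h\cdot\beta(a-3h,b+h)\,.
\]
For the other pairs we fix $\tilde y$ and argue in the same way.

(ii) Let $y\in M$ with $a+l+3\leq u(y)\leq a+2l+3$. We follow $\gamma$ from $\gamma(a_0)$ to $\gamma(a)$, then any causal curve to $\gamma(a+l)$, then $\gamma$ up to $\gamma(u(y)-3)$, and then go on to $y$. Hence at least $\beta(a,a+l)$ lifts $\tilde y$ of $y$ satisfy
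\[
 u(y)-a_0-l-3\leq\ell\coloneqq d(\tilde\gamma(a_0),\tilde y)\leq53l\,.
\]
All such lifts together have measure at least $\beta(a,a+l)\,l/2$.

Let $w$ be the point at parameter $s=1/53$ on the maximal geodesic from $\tilde\gamma(a_0)$ to $\tilde y$. Then $d(w,\tilde y)\geq\ell-l$, so $u(w)\leq u(y)-(\ell-l)+1\leq a_0+2l+4$. The set $J^+(\tilde\gamma(a_0))\cap\{u\leq a_0+2l+4\}$ has measure at most $6l\,\beta(a_0,a_0+3l)$. The claim follows from \eqref{eq:MCP}.
\end{proof}

\begin{prp}\label{prp:doubling}
We have $\beta(-L,L)\leq K_3\min\{\beta(-L,0),\beta(0,L)\}$.
\end{prp}

\begin{proof}
Each application of Lemma~\ref{lem:count}, (i), multiplies the length of the interval by $0.54$. The new interval protrudes by $3\%$ of the old length. Five applications give $\beta(-L,L)\leq K_1^5\beta(a,a+l)$, where $L/11\leq l\leq L/10$ and $[a,a+l]\subset[-1.2L,1.2L]$. By Lemma~\ref{lem:count}, (ii), and its time-dual, for $c\in\{0,L\}$ we have
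\[
 \beta(a,a+l)\leq K_2\,\beta(-2L,-2L+3l)\leq K_2^2\,\beta(c-9l,c)\leq K_2^2\,\beta(c-L,c)\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pi1}}
As in the proof of the generalized Margulis lemma in \cite{BGT12}, we use the structure theory of approximate groups. By \cite[Theorem~4.6]{Tao08} and \cite[Theorem~1.6]{BGT12}, the following holds. If finite non-empty subsets $A,A'$ of a group satisfy $|AA'|\leq K_3|A|^{1/2}|A'|^{1/2}$, then $A$ is covered by at most $K_4$ left cosets of a virtually nilpotent subgroup $\Gamma_0$, where $K_4$ depends only on $K_3$. By Proposition~\ref{prp:doubling} this applies to $A=B(-L,0)$ and $A'=B(0,L)$. We fix $L=\max\{10^4,6K_4\}$.

We claim that $B(c-3,c+3)$ generates $\Gamma$ for each $|c|\leq L$. The lift of $\Sigma_c$ is connected. It is covered by its non-empty intersections with the open sets $I^+(\phi\tilde\gamma(c-3))$, $\phi\in\Gamma$. Suppose that the sets for $\phi$ and $\phi'$ share a point of this lift. This point lies in $I^-(\phi''\tilde\gamma(c+3))$ for some $\phi''$. Then $\phi^{-1}\phi''$ and $\phi'^{-1}\phi''$ belong to $B(c-3,c+3)$. The claim follows by connectedness.

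For $0\leq6i\leq L$, let $\mathcal Y_i$ be the image of $B(-6i,0)$ in $\Gamma/\Gamma_0$. These sets are non-empty, increase with $i$, and have at most $K_4$ elements. So $\mathcal Y_i=\mathcal Y_{i+1}$ for some $i$. Then the generating set $B(-6i-6,-6i)$ maps the finite set $\mathcal Y_i$ into itself, and hence permutes it. Thus $\mathcal Y_i=\Gamma/\Gamma_0$, and $\Gamma_0$ has finite index. \qed

\subsection{Proof of Corollary~\ref{cor:life}}
Any two points $x,y$ that are not timelike related lie on a common Cauchy hypersurface. Indeed, for $S\in\Cauchy_M$ we can take the boundary of the past set
\[
 \big(I^-(S)\cup I^-(x)\cup I^-(y)\big)\setminus\big(J^+(x)\cup J^+(y)\big)\,.
\]
In particular, $\Theta(M)>0$. We may assume that $\Theta(M)<\infty$, and we rescale so that $\Theta(M)=1$.

Suppose that some timelike curve has length at least $2T_0$, with $T_0\geq20R$ as in Theorem~\ref{thm:pi1}. Then there is a geodesic $\gamma$ as in (H2) with $T=T_0$. A point $x$ that violates (H3) is timelike related to neither $\gamma(s-1)$ nor $\gamma(s+1)$. So two Cauchy hypersurfaces through $x$ would have $d_J$-distance at least $2$, which is impossible. Hence $(M,g,\gamma)$ is admissible, in contradiction to Theorem~\ref{thm:pi1}. \qed

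\appendix
\section{Mean curvature comparison}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Consider a unit speed geodesic of length $\ell$ that realizes the maximum in (ii). It is orthogonal to $S'$ and $S$. We sum the second variations of length in the directions $\varphi E_1,\dots,\varphi E_n$, where the $E_i$ are parallel, orthonormal, and normal to the geodesic. By (H1) we obtain
\[
 \varphi(\ell)^2H_S(x)-\varphi(0)^2H_{S'}(x')\leq n\int_0^\ell\big(\varphi'^2+T^{-2}\varphi^2\big)\,d\tau\,.
\]
The choice $\varphi=1$ proves (ii); this is the argument of Brill and Flaherty \cite{BF76}. For (i) we replace $S'$ by $p$ and take $\varphi=\sinh(\tau/T)/\sinh(\ell/T)$. This gives $H\leq\frac nT\coth(\ell/T)\leq3n/T$, since $\ell\geq T/2$. The statement for $b^+$ is the time-dual.

For (iii), let $\Psi_s$ move almost every point a distance $s$ along its maximal geodesic to $q$. This map is injective. By the time-dual of \eqref{eq:BG}, its Jacobian on $\mathcal K$ is at least $1-3ns/T$ for small $s>0$. Hence
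\[
 (1-3ns/T)\int_{\mathcal K}\chi\circ\Psi_s\,d\vol\leq\int_{\mathcal K}\chi\,d\vol\,.
\]
Since $X$ is bounded on $\mathcal K$ and $\chi$ is Lipschitz, we may differentiate at $s=0$ by dominated convergence. The statement for $Y$ is the time-dual.
\end{proof}

\begin{thebibliography}{BGMOS24}
\bibitem[AG90]{AG90} U.~Abresch, D.~Gromoll, \emph{On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc. 3 (1990), 355--374.
\bibitem[BE99]{BE99} H.~Bahn, P.~Ehrlich, \emph{A Brunn--Minkowski type theorem on the Minkowski spacetime}, Canad. J. Math. 51 (1999), 449--469.
\bibitem[Ba84]{Ba84} R.~Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. 94 (1984), 155--175.
\bibitem[Ba88]{Ba88} R.~Bartnik, \emph{Remarks on cosmological spacetimes and constant mean curvature surfaces}, Comm. Math. Phys. 117 (1988), 615--624.
\bibitem[BEE96]{BEE96} J.~Beem, P.~Ehrlich, K.~Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.
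\bibitem[BS03]{BS03} A.~Bernal, M.~S\'anchez, \emph{On smooth Cauchy hypersurfaces and Geroch's splitting theorem}, Comm. Math. Phys. 243 (2003), 461--470.
\bibitem[BGMOS24]{BGMOS24} M.~Braun, N.~Gigli, R.~McCann, A.~Ohanyan, C.~S\"amann, \emph{An elliptic proof of the splitting theorems from Lorentzian geometry}, arXiv:2410.12632.
\bibitem[BGT12]{BGT12} E.~Breuillard, B.~Green, T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.
\bibitem[BF76]{BF76} D.~Brill, F.~Flaherty, \emph{Isolated maximal surfaces in spacetime}, Comm. Math. Phys. 50 (1976), 157--165.
\bibitem[CM24]{CM24} F.~Cavalletti, A.~Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. 12 (2024), 417--534.
\bibitem[CC96]{CC96} J.~Cheeger, T.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.
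\bibitem[Es88]{Es88} J.-H.~Eschenburg, \emph{The splitting theorem for space-times with strong energy condition}, J. Differential Geom. 27 (1988), 477--491.
\bibitem[FY92]{FY92} K.~Fukaya, T.~Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.
\bibitem[Ga84]{Ga84} G.~Galloway, \emph{Splitting theorems for spatially closed space-times}, Comm. Math. Phys. 96 (1984), 423--429.
\bibitem[Ga89]{Ga89} G.~Galloway, \emph{The Lorentzian splitting theorem without the completeness assumption}, J. Differential Geom. 29 (1989), 373--387.
\bibitem[Ga19]{Ga19} G.~Galloway, \emph{Existence of CMC Cauchy surfaces and spacetime splitting}, arXiv:1902.08803.
\bibitem[GLO26]{GLO26} G.~Galloway, E.~Ling, A.~Ohanyan, \emph{Cosmological rigidity in $3$ spacetime dimensions}, arXiv:2611.34800.
\bibitem[GMO26]{GMO26} G.~Galloway, R.~McCann, A.~Ohanyan, \emph{Failure of local equi-Lipschitzness for families of Lorentz distances to Cauchy surface foliations}, preprint, 2026.
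\bibitem[Ge83]{Ge83} C.~Gerhardt, \emph{$H$-surfaces in Lorentzian manifolds}, Comm. Math. Phys. 89 (1983), 523--553.
\bibitem[Ge00]{Ge00} C.~Gerhardt, \emph{Hypersurfaces of prescribed mean curvature in Lorentzian manifolds}, Math. Z. 235 (2000), 83--97.
\bibitem[GKOS22]{GKOS22} M.~Graf, E.-A.~Kontou, A.~Ohanyan, B.~Schinnerl, \emph{Hawking-type singularity theorems for worldvolume energy inequalities}, arXiv:2209.04347.
\bibitem[KW11]{KW11} V.~Kapovitch, B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem[LP26]{LP26} C.~Lange, J.~W.~Peteranderl, \emph{Hausdorff-type metric geometry of the space of Cauchy hypersurfaces}, arXiv:2604.11783.
\bibitem[Ma47]{Ma47} S.~D.~Majumdar, \emph{A class of exact solutions of Einstein's field equations}, Phys. Rev. 72 (1947), 390--398.
\bibitem[Mc20]{Mc20} R.~McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. 8 (2020), 609--681.
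\bibitem[Mi26]{Mi26} E.~Minguzzi, \emph{A Cauchy Busemann function approach to the geometry of cosmological spacetimes with applications to Bartnik's conjecture}, arXiv:2610.17092.
\bibitem[MiS24]{MiS24} E.~Minguzzi, S.~Suhr, \emph{Lorentzian metric spaces and their Gromov--Hausdorff convergence}, Lett. Math. Phys. 114 (2024), 73.
\bibitem[MoS25]{MoS25} A.~Mondino, C.~S\"amann, \emph{Lorentzian Gromov--Hausdorff convergence and pre-compactness}, arXiv:2504.10380.
\bibitem[Ne90]{Ne90} R.~Newman, \emph{A proof of the splitting conjecture of S.-T.~Yau}, J. Differential Geom. 31 (1990), 163--184.
\bibitem[Oh26]{Oh26} A.~Ohanyan, \emph{Cosmological rigidity via $p$-harmonic temporal functions}, arXiv:2611.01456.
\bibitem[Oht07]{Oh07} S.~Ohta, \emph{On the measure contraction property of metric measure spaces}, Comment. Math. Helv. 82 (2007), 805--828.
\bibitem[St06]{St06} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006), 133--177.
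\bibitem[Ta26]{Ta26} K.~Takahashi, \emph{Bartnik's splitting conjecture and the coarse geometry of the space of Cauchy hypersurfaces}, arXiv:2611.37519.
\bibitem[Tao08]{Tao08} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008), 547--594.
\bibitem[TG13]{TG13} J.-H.~Treude, J.~Grant, \emph{Volume comparison for hypersurfaces in Lorentzian manifolds and singularity theorems}, Ann. Global Anal. Geom. 43 (2013), 233--251.
\end{thebibliography}

\end{document}
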